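\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\IC}{\mathbb C}
\newcommand{\ID}{\mathbb D}
\newcommand{\IP}{\mathbb P}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\kd}{\mathcal D}
\newcommand{\ko}{\mathcal O}
\newcommand{\kp}{\mathcal P}
\newcommand{\kq}{\mathcal Q}
\newcommand{\kt}{\mathcal T}
\newcommand{\ky}{\mathcal Y}
\newcommand{\kz}{\mathcal Z}
\newcommand{\bV}{\mathbf V}
\newcommand{\Db}{{\bf D^b}}
\newcommand{\Df}{{\bf D}_{\rm f}}
\newcommand{\Dsg}{{\bf D}_{\rm sg}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Aut}{{\rm Aut}}
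\newcommand{\St}{{\rm St}}

\begin{document}

\title{Groups generated by $\IP$-twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Huybrechts and Thomas \cite{HT} proved that every $\IP^n$-object $E$ on a smooth projective variety $X$ gives an autoequivalence $P_E$ of $\Db(X)$. A hyperk\"ahler manifold carries infinitely many such objects, and they have not been classified. One would nevertheless like to know what group their twists generate. There are several pointers:

$\bullet$ The twists are modelled on Dehn twists. Answering a question of Ivanov, Dahmani \cite{D} showed that suitable high powers of the Dehn twists on a closed surface satisfy only the evident commutation and conjugation relations. His exponent depends on the surface.

$\bullet$ On a K3 surface, $\IP$-twists are squares of the spherical twists of \cite{ST}. For Picard rank one, Bayer and Bridgeland \cite{BB} determined the group they generate by means of stability conditions.

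$\bullet$ For $n\geq2$ the closest result is due to Hochenegger and Krug \cite{HK2}. Two distinct twists along non-orthogonal objects generate a free group, provided the objects can be made spherical simultaneously. Symplectic versions are in \cite{Ke,To}.

\smallskip

Here we treat all $\IP^n$-objects at once, with no hypothesis on them or on $X$. Let $\kp$ be the set of $\IP^n$-objects up to isomorphism and shift. The theorem of Huybrechts and Thomas provides a homomorphism
$$\big\langle\, x_E\ (E\in\kp)\ \big|\ x_Ex_Fx_E^{-1}=x_{P_E^N(F)}\,\big\rangle\longrightarrow\Aut(\Db(X)),\qquad x_E\mapsto P_E^N.$$
We prove that \emph{it is injective for every $N\geq483$, on every smooth projective variety} (Theorem \ref{main}).

The estimate behind this also applies to the group generated by the twists themselves. \emph{For every projective hyperk\"ahler manifold, this group is acylindrically hyperbolic modulo shifts, and so is a subgroup of finite index in $\Aut(\Db(X))$.} In particular, every countable group embeds into a quotient of $\Aut(\Db(X))$ (Theorem \ref{hk}).

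The constant $483$ is not meant to be optimal, and we cannot decide whether the presentation holds for $N=1$. Our method does need a lower bound on the exponent (Example \ref{A2}).

The main step is to measure how far one $\IP^n$-object winds around another (Proposition \ref{rotation}). This imitates subsurface projections, and Lemmas \ref{dlemma} and \ref{Dlemma} are analogues of Behrstock's inequality \cite{Be}. We do not pass to spherical objects on a deformation $j:X\hookrightarrow\mathcal X$, as a suitable one need not exist. Instead, Lemma \ref{sharp} supplies a substitute for the functor $j^*j_*$ of \cite{HT} which is always available.

\section{Distances between $\IP^n$-objects}

Let $X$ be a smooth complex projective variety of dimension $2n>0$. All functors are derived. Recall that $E\in\Db(X)$ is a \emph{$\IP^n$-object} if $E\otimes\omega_X\cong E$ and $\Ext^*(E,E)\cong\IC[h]/(h^{n+1})$ with $\deg h=2$. By \cite[Sect.\ 2]{HT}, the twist $P_E$ is an autoequivalence which acts trivially on $K(X)$, sends $E$ to $E[-2n]$, and fixes every $F$ with $\Ext^*(E,F)=0$. Moreover, $P_{E[1]}\cong P_E$ and $\Phi P_E\Phi^{-1}\cong P_{\Phi(E)}$ for any autoequivalence $\Phi$ (see \cite[Lemma 2.4]{Kr}).

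\begin{definition}
Two elements $E,F\in\kp$ are \emph{orthogonal} if $\Ext^*(E,F)=0$, and \emph{compatible} if they are orthogonal or equal. Otherwise they \emph{cross}, and $\ell(E,F)$ denotes the difference between the highest and the lowest degree of $\Ext^*(E,F)$. We write $\St(E)$ for the set of elements compatible with $E$.
\end{definition}

By Serre duality, these relations and the number $\ell(E,F)$ are symmetric in $E$ and $F$.

\begin{definition}
Suppose $K$ and $L$ cross $E$. The \emph{excess} of the pair $(K,L)$ is
$$e=\max\{0,\ \ell(K,L)-\ell(K,E)-\ell(E,L)\}$$
if $K$ and $L$ cross, and $e=0$ otherwise. Its \emph{length} is $1+e/(14n)$. Let $d_E(K,L)$ be the least total length of the consecutive pairs in a sequence $K=K_0,\ldots,K_q=L$, $q\geq0$, of elements crossing $E$.
\end{definition}

Thus $d_E$ is a metric on the set of elements crossing $E$. The family of these metrics is invariant under $\Aut(\Db(X))$.

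\begin{lemma}\label{dlemma}
{\rm i)} If $d_E(K,L)>1$, then $K$ and $L$ cross,
$$\ell(K,L)>\ell(K,E)+\ell(E,L),\qquad\text{and}\qquad d_K(E,L)\leq1.$$

{\rm ii)} Suppose consecutive terms of $F_0,\ldots,F_m$ cross and $d_{F_i}(F_{i-1},F_{i+1})>2$ for $0<i<m$. Then for all $i>0$ the element $F_0$ crosses $F_i$, and $d_{F_i}(F_0,F_{i-1})\leq1$ and $\ell(F_0,F_i)\geq i-1$.
\end{lemma}

\begin{proof}
In i) the excess of $(K,L)$ must be positive. Then $\ell(E,L)<\ell(K,L)$, so $(E,L)$ has excess zero with respect to $K$. For ii) use induction: the assertion for $i$ gives $d_{F_i}(F_0,F_{i+1})>1$, and i) gives the assertion for $i+1$.
\end{proof}

We need a second distance, which also takes the objects orthogonal to $E$ into account. Call $\ky\subset\kp$ \emph{closed} if $P_F(\ky)=\ky$ for all $F\in\ky$. The sets $\kp$ and $\St(E)$ are closed, and so are intersections of closed sets.

\begin{definition}
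We say that $F$ \emph{separates} $K$ and $L$ if it crosses both and $d_F(K,L)>3$. For a closed set $\ky$, the pair $(K,L)$ is \emph{$\ky$-tame} if no element of $\ky$ separates $K$ and $L$. Let $D_E=D_E^\ky$ be the distance (possibly infinite) in the graph whose vertices are all elements of $\kp$ crossing $E$ and whose edges are the $(\ky\cap\St(E))$-tame pairs.
\end{definition}

Compatible pairs are always tame. We fix $\ky$ for the rest of the section.

\begin{lemma}\label{Dlemma}
If $D_E(K,L)\geq3$, then $K$ and $L$ cross and $D_K(E,L)\leq1$.
\end{lemma}

\begin{proof}
The first assertion is clear. Suppose $F\in\ky\cap\St(K)$ separates $E$ and $L$. Then $D_E(K,F)\leq1$, so $D_E(F,L)\geq2$, and some $G\in\St(E)$ separates $F$ and $L$. By Lemma \ref{dlemma}, $d_F(G,L)\leq1$ and $d_F(E,G)\leq1$. This contradicts $d_F(E,L)>3$.
\end{proof}

\begin{lemma}\label{lambda}
There is a symmetric function $\lambda$ from crossing pairs to positive integers, invariant under the twists along elements of $\ky$, such that $D_E(K,L)\geq5$ implies $\lambda(K,E)<\lambda(K,L)$.
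\end{lemma}

\begin{proof}
Call $E_0,\ldots,E_m$ a chain of length $m\geq1$ if consecutive terms cross and $D_{E_i}(E_{i-1},E_{i+1})\geq4$ for $0<i<m$. By Lemma \ref{Dlemma} and induction, $E_0$ crosses $E_m$ and $D_{E_m}(E_0,E_{m-1})\leq1$. So if $D_E(K,L)\geq5$, any chain from $K$ to $E$ can be extended by $L$. We may therefore take for $\lambda(K,L)$ the maximal length of a chain from $K$ to $L$, once we know that it is finite.

Given a chain, put $F_0=E_0$ and $F_m=E_m$. For $i=m-1,\ldots,1$ choose $F_i\in\St(E_i)$ separating $E_{i-1}$ and $F_{i+1}$. This is possible because $F_{i+1}$ crosses $E_i$ and is compatible with $E_{i+1}$, so that $D_{E_i}(E_{i-1},F_{i+1})\geq3$. Now $F_{i-1}$ crosses $F_i$ and is compatible with $E_{i-1}$, whence $d_{F_i}(F_{i-1},F_{i+1})>2$. By Lemma \ref{dlemma}, $m\leq\ell(E_0,E_m)+1$.
\end{proof}

\section{Powers of $\IP^n$-twists}

We now show that $P_E^k$ moves every object crossing $E$ by a $d_E$-distance which grows linearly in $|k|$. The idea is that a short path would produce a non-nilpotent endomorphism of negative degree, in a category where there are none.

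Fix a $\IP^n$-object $E$ and write $P=P_E$ and $A=\Ext^*(E,E)$. For $F\in\Db(X)$ let $V(F)$ be the graded $A$-module $\Ext^*(E,F)$. It is a direct sum of shifts of modules $\IC[h]/(h^\alpha)$, which we call Jordan blocks of size $\alpha$. If $V(F)\neq0$, let $a(F)$ and $b(F)$ be its lowest and highest degree.

The construction of $P$ in \cite{HT} yields triangles
\begin{equation}\label{tri}
\begin{gathered}
G\xrightarrow{\,t\,}PG\to Z(G)\to G[1],\\
V(G)\otimes E[1]\to Z(G)\to V(G)\otimes E\xrightarrow{\,H\,}V(G)\otimes E[2],
\end{gathered}
\end{equation}
which come from triangles of Fourier--Mukai kernels. Up to sign, $H=h\otimes1-1\otimes h$ and the composite $V(G)\otimes E[1]\to G[1]$ is evaluation. Since $A$ is a Frobenius algebra, Serre duality says that $V$ induces an isomorphism
\begin{equation}\label{serre}
\Ext^*(F,E)\cong\Hom_A^*(V(F),A).
\end{equation}

\begin{lemma}\label{lift}
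{\rm i)} One has $V(t)=0$, and there is an isomorphism of $A$-modules $V(PG)\cong V(G)[-2n]$, natural in $G$.

{\rm ii)} If $\Ext^{j+1}(F,G)=0$, then every $A$-linear map $V(F)\to V(G)$ of degree $j-2n$ is induced by a morphism $F\to PG[j]$.
\end{lemma}

\begin{proof}
Apply $V$ to (\ref{tri}). Evaluation identifies the cokernel of $H$ on $V(G)\otimes A$ with $V(G)$. Hence $V(t)=0$, and $V(PG)\to V(G)\otimes A$ is injective with image
$$\ker H=\Big\{\sum_{i=0}^n vh^i\otimes h^{n-i}\ \Big|\ v\in V(G)\Big\}\cong V(G)[-2n].$$

For ii) we may assume $j=0$. By (\ref{serre}), the given map $V(F)\to\ker H$ comes from a morphism $F\to V(G)\otimes E$ whose composite with $H$ vanishes. This lifts to $Z(G)$, and then to $PG$ because $\Ext^1(F,G)=0$.
\end{proof}

There need not be a natural transformation ${\rm id}\to[2]$ inducing $h$ on $E$. After twisting twice, there is one.

\begin{lemma}\label{sharp}
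There is a Fourier--Mukai functor $F\mapsto F^\sharp$ with functorial triangles
$$F[-2]\to P^2F[4n]\to F^\sharp\to F[-1]$$
which induce natural exact sequences
$$0\to V(F)/V(F)h\to V(F^\sharp)\to\ker\big(h|_{V(F)}\big)[-1]\to0.$$
\end{lemma}

\begin{proof}
For any kernel $\mathcal K$ one has $\Ext^*(E^\vee\boxtimes E,\mathcal K)\cong V(\Phi_{\mathcal K}E)$, naturally in $\mathcal K$. So Serre duality on $X\times X$ gives
\begin{equation}\label{kernel}
\Ext^j(\ko_\Delta,E^\vee\boxtimes E)\cong\Ext^{4n-j}(E,E)^*.
\end{equation}
It also shows that a non-zero element $\kappa$ of this group has non-zero composite with some element of $\Ext^*(E^\vee\boxtimes E,\ko_\Delta)$. Hence the value $\kappa_E$ at $E$ of the associated natural transformation is non-zero.

Let $\kq_1,\kq_2$ be the kernels of $P,P^2$. Composing (\ref{tri}) with $P$ gives triangles
$$\kq_1\to\kq_2\to\kz,\qquad\kz\to E^\vee\boxtimes PE\xrightarrow{\,H'\,}E^\vee\boxtimes PE[2],$$
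where $H'=h^\vee\boxtimes1-1\boxtimes P(h)$. As $PE\cong E[-2n]$, there is by (\ref{kernel}) a non-zero morphism $\kappa:\ko_\Delta\to E^\vee\boxtimes PE[4n+2]$.

Consider $\kappa_E:E\to A\otimes PE[4n+2]$. Naturality of $\kappa$ and commutativity of $A$ give $(h\otimes1)\kappa_E=\kappa_Eh$. Lemma \ref{lift} i) shows that $V(P(h))$ is multiplication by $h$, so also $(1\otimes P(h))\kappa_E=\kappa_Eh$. Thus $(H'\kappa)_E=0$. Therefore $H'\kappa=0$, and $\kappa$ lifts to $\kz[4n+2]$.

The obstruction to lifting further lies in $\Ext^{4n+3}(\ko_\Delta,\kq_1)$. This group vanishes by (\ref{tri}) and (\ref{kernel}), since $\Ext^i(\ko_\Delta,\ko_\Delta)=0$ for $i>4n$. We obtain $u:\ko_\Delta\to\kq_2[4n+2]$ with $u_E\neq0$, and take the cone of $u[-2]$ as the kernel of $\sharp$.

Write $u_E=\theta h$ with an isomorphism $\theta:E\to P^2E[4n]$. For $v\in V(F)$ one has $u_Fv=P^2(v)\theta h$. So under the natural isomorphism $V(F)\cong V(P^2F[4n])$, $v\mapsto P^2(v)\theta$, the map $V(u_F)$ is multiplication by $h$. The exact sequence follows.
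\end{proof}

The functor $V$ lifts to an exact functor $\bV:\Db(X)\to\Df(A)$ to the derived category of dg $A$-modules with finite-dimensional cohomology. Let $S=A/(h)$, and let $\Dsg(A)$ be the quotient of $\Df(A)$ by the perfect modules. The standard facts we use about these categories are collected in the appendix.

\begin{lemma}\label{split}
Let $F$ be a $\IP^n$-object crossing $E$. Then all Jordan blocks of $V(F)$ have size at most $n$, and $\bV(F^\sharp)$ is a non-zero direct sum of shifts of $S$.
\end{lemma}

\begin{proof}
By (\ref{serre}), a block of size $n+1$ would make a shift of $E$ a direct summand of the indecomposable object $F$.

Let $\varphi$ be an endomorphism of $V(F)$ acting on the blocks by pairwise distinct scalars. As $\Ext^{2n+1}(F,F)=0$, Lemma \ref{lift} gives $f,f_0:F\to PF[2n]$ inducing $\varphi$ and the identity. By Lemma \ref{sharp}, $\bV(f_0^\sharp)$ is invertible. Decompose $\bV(F^\sharp)$ into generalized eigenspaces of $\bV(f_0^\sharp)^{-1}\bV(f^\sharp)$. There is one summand $M$ for each block.

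If the block has size $\alpha$ and is generated in degree $i$, then $H^*(M)$ is two-dimensional, in degrees $i$ and $i+2\alpha-1$. So $M$ is an extension of $S[-i]$ by $S[-i-2\alpha+1]$, with class in $\Ext_A^{2-2\alpha}(S,S)$. For $2\leq\alpha\leq n$ this group is zero. For $\alpha=1$ the class is a scalar, which vanishes because $M\neq0$.
\end{proof}

Now let $E=E_1,\ldots,E_m$ be pairwise orthogonal $\IP^n$-objects. Let $\kt$ be the thick subcategory they generate and put $\kd=\Db(X)/\kt$. Then $P_{E_i}G\cong G$ in $\kd$. The functor $\sharp$ descends to $\kd$, and $\bV$ descends to a functor $\kd\to\Dsg(A)$.

\begin{lemma}\label{bounded}
For all $F,G$ one has $\Hom_\kd(F,G[j])=0$ for $j\ll0$.
\end{lemma}

\begin{proof}
Form $G=G_0\to G_1\to\cdots$ by applying the transformations $t$ for $E_1,\ldots,E_m$ cyclically. By Lemma \ref{lift}, $\varinjlim\Ext^*(T,G_c)=0$ for $T=E_i$, and hence for all $T\in\kt$. So every morphism $F\to G[j]$ in $\kd$ is represented by some $F\to G_c[j]$.

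By (\ref{tri}), the cone of $G_c\to G_{c+1}$ is built from $\Ext^*(E_i,G_c)\otimes E_i$ and its shift by one, for some $i$. The degrees of $\Ext^*(E_i,G_c)$ do not decrease with $c$. Hence $\Ext^*(F,G_c)$ is bounded below uniformly in $c$.
\end{proof}

In the next two lemmas $F$ and $G$ are $\IP^n$-objects crossing $E$.

\begin{lemma}\label{up}
Let $\delta=b(G)-a(F)$ and $e\geq0$. Suppose $\Ext^i(F,G)=0$ for $i\geq\delta+4n+e$. Then for $j\geq\delta+8n+e$ the map
$$\Hom_\kd(F^\sharp,G^\sharp[j])\to\Hom_{\Dsg(A)}(\bV F^\sharp,\bV G^\sharp[j])$$
is surjective.
\end{lemma}

\begin{proof}
By (\ref{tri}), the groups $\Ext^i(F,Z(G))$ and $\Ext^i(F,Z(PG))$ vanish for $i>\delta+4n$. The groups $\Ext^i(Z(F),G)$ and $\Ext^i(Z(PF),G)$ vanish for $i>\delta+1$. Therefore
$$\Ext^{j+1}(F,G)=\Ext^{j+4n+2}(F,P^2G)=\Ext^{j-4n}(P^2F,G)=0,$$
and Lemma \ref{sharp} gives $\Ext^{j+1}(F^\sharp,G^\sharp)=0$. Also, there are no non-zero morphisms $\bV F^\sharp\to\bV G^\sharp[j]$ in $\Df(A)$, as $j>\delta+1=b(G^\sharp)-a(F^\sharp)$.

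By Lemma \ref{app} i), a given morphism in $\Dsg(A)$ is represented by some $\varphi:\bV F^\sharp\to\bV G'$ in $\Df(A)$, where $G^\sharp[j]\to G'\to T$ is a triangle with $T\in\langle E\rangle$. By the same lemma, the composite of $\varphi$ with $\bV G'\to\bV T$ comes from a morphism $F^\sharp\to T$. This lifts to some $f:F^\sharp\to G'$, since $\Ext^{j+1}(F^\sharp,G^\sharp)=0$. Then $\varphi-\bV(f)$ factors through $\bV G^\sharp[j]$, and so is zero.
\end{proof}

A \emph{drop} from $F$ to $G$ is a morphism $\eta:F^\sharp\to G^\sharp[j]$ in $\kd$, with
$$j<a(G)-b(F)+4n,$$
such that the identity of some shift of $S$ factors through $\bV(\eta)$ in $\Dsg(A)$.

\begin{lemma}\label{down}
If there is no drop from $F$ to $G$, then $F$ and $G$ cross and $\Ext^i(F,G)\neq0$ for some $i<a(G)-b(F)+4n$.
\end{lemma}

\begin{proof}
Choose a block of $V(F)$ ending in degree $b(F)$ and a block of $V(G)$ starting in degree $a(G)$, of sizes $\alpha$ and $\beta$. Map the first to the second, injectively if $\alpha\leq\beta$ and surjectively otherwise, and extend by zero. The resulting map is non-zero on the kernel or on the cokernel of $h$. Its degree is $j-2n$, where
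$$j=a(G)-b(F)+2\max\{\alpha,\beta\}-2+2n\leq a(G)-b(F)+4n-2.$$
If $\Ext^{j+1}(F,G)=0$, this map is induced by some $f:F\to PG[j]$, and $V(f^\sharp)\neq0$. By Lemma \ref{split}, applied to $F$ and $PG$, the morphism $f^\sharp$ then defines a drop. So if there is no drop, we can take $i=j+1$.

In particular $F$ and $G$ are not orthogonal. If $G$ is a shift of $F$, we may assume $G=F$. Then $0\leq i<a(F)-b(F)+4n$, so the identity would be a drop.
\end{proof}

\begin{proposition}\label{rotation}
Let $E=E_1,\ldots,E_m\in\kp$ be pairwise orthogonal and let $g=P_{E_1}^{k_1}\cdots P_{E_m}^{k_m}$ with $|k_1|\geq7$. Then for every $K\in\kp$ crossing $E$,
$$d_E(K,gK)>|k_1|/7.$$
\end{proposition}

\begin{proof}
Replacing $g$ by $g^{-1}$, we may assume $k_1<0$. Let $K_0=K,\ldots,K_q=gK$, $q\geq1$, be objects crossing $E$, and let $e_i$ be the excess of $(K_i,K_{i+1})$. It suffices to prove
\begin{equation}\label{goal}
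2n|k_1|<\sum_{i=0}^{q-1}(14n+e_i).
\end{equation}
(The case $q=1$ then also shows that $gK\neq K$ in $\kp$.)

If there is a drop from $K_i$ to $K_{i+1}$, put $M_i=K_{i+1}$. Otherwise put $M_i=K_i$. By Lemma \ref{down}, in both cases there is a drop $\eta_i:K_i^\sharp\to M_i^\sharp[j_i]$. Choose morphisms
$$\iota_i:S[r_i]\to\bV K_i^\sharp,\qquad\pi_i:\bV M_i^\sharp[j_i]\to S[r_i]$$
with $\pi_i\bV(\eta_i)\iota_i={\rm id}$. Identify $K_q^\sharp$ with $K_0^\sharp$ in $\kd$, and put $\iota_q=\iota_0$ and $r_q=r_0$.

Let $\delta_i=b(K_{i+1})-a(M_i)$. We claim that $\Ext^*(M_i,K_{i+1})$ lives in degrees less than $\delta_i+4n+e_i$. If $M_i=K_{i+1}$, this holds because $\delta_i\geq0$. Otherwise its lowest degree is less than $a(K_{i+1})-b(K_i)+4n$ by Lemma \ref{down}, and the claim follows from
$$\ell(K_i,K_{i+1})\leq b(K_i)-a(K_i)+b(K_{i+1})-a(K_{i+1})+e_i.$$

Since $S\cong S[2n]$ in $\Dsg(A)$, there is an integer $j_i'$ with
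$$\delta_i+8n+e_i\leq j_i'<\delta_i+10n+e_i\qquad\text{and}\qquad S[r_i]\cong S[r_{i+1}+j_i+j_i'].$$
By Lemma \ref{up}, the composite of $\pi_i$, this isomorphism and $\iota_{i+1}$ comes from a morphism $\zeta_i:M_i^\sharp\to K_{i+1}^\sharp[j_i']$ in $\kd$. Compose all the $\zeta_i\eta_i$ to obtain $f:K^\sharp\to K^\sharp[J]$, where
$$J<\sum_i\big(b(K_{i+1})-b(K_i)+14n+e_i\big)=2nk_1+\sum_i(14n+e_i).$$
By construction, $\bV(f)\iota_0$ is the composite of an isomorphism $S[r_0]\cong S[r_0+J]$ with $\iota_0[J]\neq0$. So $f$ is not nilpotent, and $J\geq0$ by Lemma \ref{bounded}. This proves (\ref{goal}).
\end{proof}

\section{Relations}

We pass from Proposition \ref{rotation} to arbitrary products of twists by viewing a product as the monodromy of a punctured disc and applying Euler's formula.

\begin{definition}
A \emph{word} $w$ is a sequence of letters $(E_1,k_1),\ldots,(E_r,k_r)$ with $E_i\in\kp$ and $|k_i|\geq483$. We call the $E_i$ its \emph{objects} and put $g_w=P_{E_1}^{k_1}\cdots P_{E_r}^{k_r}$. Two words are \emph{equivalent} if they are related by \emph{Hurwitz moves}
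$$(E,k),(F,l)\ \longleftrightarrow\ (P_E^kF,l),(E,k)$$
of consecutive letters. A word is \emph{reduced} if in every equivalent word the objects are pairwise distinct.
\end{definition}

Hurwitz moves preserve $g_w$, as well as the property that all objects lie in a given closed set. They allow us to carry any one letter, unchanged, to any position. Consecutive letters of a reduced word form a reduced word.

Suppose the objects of $w$ lie in a closed set $\ky$. A \emph{$\ky$-polygon} for $w$ with $p\geq1$ sides is a sequence $(K_j)_{j\in\IZ}$ in $\kp$ such that $K_{j+p}=g_wK_j$ and all pairs $(K_j,K_{j+1})$ are $\ky$-tame. It is enough to specify $p+1$ consecutive terms.

\begin{proposition}\label{polygon}
Let $w$ be a non-empty reduced word with objects in a closed set $\ky$. Let $(K_j)$ be a $\ky$-polygon for $w$ with $p\leq23$ sides. Then some object of some word equivalent to $w$ is compatible with some $K_j$.
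\end{proposition}

We first derive two consequences. For a word of given length, they use the proposition only for words of at most that length. They are therefore available in its inductive proof.

\begin{corollary}\label{cor}
Let $w$ be a reduced word.

{\rm i)} If $g_w$ fixes $K\in\kp$, then all objects of $w$ lie in $\St(K)$.

{\rm ii)} Suppose $\ky$ is closed, the objects of $w$ lie in $\ky\cap\St(E)$, and $E$ is one of them. Then $D^\ky_E(K,g_wK)\geq24$ for all $K$ crossing $E$.
\end{corollary}

\begin{proof}
Take a polygon with $p\leq23$ sides and carry the letter given by the proposition to the right-hand end. So $w$ is equivalent to $w',(F,k)$ with $F\in\St(K_j)$. Then $K_{j+p}=g_{w'}K_j$, and $K_j,\ldots,K_{j+p}$ define a polygon for the shorter reduced word $w'$.

For i), iterate this with the constant $\kp$-polygon $K$. We find an equivalent word with all objects in the closed set $\St(K)$.

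If ii) fails, there is a $(\ky\cap\St(E))$-polygon with at most $23$ sides, all of whose terms cross $E$. Then $F\neq E$. As all twists involved fix $E$, it is still an object of $w'$, and all terms of the new polygon cross it. The procedure would never stop, which is absurd.
\end{proof}

\begin{proof}[Proof of Proposition \ref{polygon}]
Let $w$ be a shortest counterexample, over all closed sets. Thus all objects of all equivalent words cross all $K_j$.

Suppose the objects of $w$ are pairwise orthogonal. Tameness gives $d_{E_1}(K_0,g_wK_0)\leq3p\leq69$. Since $483=7\cdot69$, this contradicts Proposition \ref{rotation}. So two objects of $w$ cross.

\smallskip
\emph{Step 1: Cells.} A \emph{cell} is a word with a distinguished letter whose object, the \emph{leader}, is compatible with all its objects. Hurwitz moves act on sequences of cells by moving one cell past its neighbour. We claim that $w$ is equivalent to a concatenation of cells $w_1,\ldots,w_s$, $s\geq2$, which are in \emph{general position}. This means that their leaders cross pairwise after any sequence of such moves.

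Start with each letter as a cell, and mark one whose object crosses another object of $w$. Treat the remaining letters in turn, keeping the marked cells in general position with respect to moves of the whole sequence. If the letter can be marked, mark it. If not, then after some moves its object is compatible with the leader of a marked cell. Carry it next to that cell and add it to the cell. General position persists, since moves of the new sequence are composites of moves of the old one.

In the end all cells are marked. If only one were left, the object marked first would be compatible with all the others. This property of a letter is invariant under Hurwitz moves and fails in $w$. Hence $s\geq2$.

\smallskip
\emph{Step 2: The disc.} Take a closed disc $\ID$ with marked points $b_0,\ldots,b_{p-1}$ on its boundary and $v_1,\ldots,v_s$ inside. Choose disjoint arcs from $b_0$ to the $v_i$. They determine a local system of sets on $\ID\setminus\{v_1,\ldots,v_s\}$ with fibre $\kp$, monodromy $g_{w_i}$ around $v_i$, and monodromy $g_w$ around $\partial\ID$. The braid group acts transitively on isotopy classes of such systems of arcs. So another choice changes $w_1,\ldots,w_s$ by Hurwitz moves.

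The leader of $w_i$ is fixed by $g_{w_i}$ and defines a section near $v_i$. By transport along $\partial\ID$, the $K_j$ define elements of the fibres at the $b_j$. We call these the \emph{labels} of the marked points.

We shall consider connected graphs in $\ID$ which contain $\partial\ID$, whose vertices are the marked points, and whose faces have at least three sides. A vertex may occur as several corners of one face. Corners at the $v_i$ are called \emph{inner}. Trivializing the local system on a face turns the labels of its corners into elements of $\kp$. They are well defined up to simultaneous monodromy, which preserves $D=D^\ky$ and $\lambda$. We use the same symbol for a corner and its label.

We claim that \emph{an inner corner crosses every other corner of its face}. Join the two corners by a chord in the face. If the chord has distinct end points, choose the system of arcs adapted to it. The claim then follows from general position or from the assumption on $w$.

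Otherwise the chord is a loop at some $v_i$. It encloses an edge, and therefore another marked point, since no face is a monogon. For a suitable system of arcs, the two labels are $E$ and $g_{w'}E$. Here $E$ is the leader of one cell and $w'$ is a non-empty concatenation of other, consecutive cells. The labels are not orthogonal, because $\chi(E,g_{w'}E)=n+1$. They are not equal either, by general position and Corollary \ref{cor} i) for the shorter word $w'$.

\smallskip
\emph{Step 3: Good graphs.} Call a graph \emph{good} if $D_z(x,y)\leq4$ whenever $xy$ is a side of a face and $z$ is an inner corner of that face other than $x,y$. For sides on $\partial\ID$, tameness gives $D_z(x,y)\leq1$.

Consider the graphs which become trees when $\partial\ID$ is collapsed to a point. They have a single face, with $p+2s$ sides. Choose one for which the sum of $\lambda$ over the $s$ edges of the tree is minimal. This graph is good. Indeed, suppose $D_z(x,y)\geq5$. Deleting the edge $xy$ cuts the tree into two parts, and we may assume that $z$ lies in the same part as $x$. Replacing $xy$ by the chord $zy$ gives a tree with smaller sum, by Lemma \ref{lambda}.

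Now add chords between non-adjacent corners, at least one of them inner, for as long as the graph remains good. This process is finite. In the resulting graph, the \emph{angle} at an inner corner $v$ with adjacent corners $u,u'$ is defined as $D_v(u,u')$.

We claim that \emph{all angles are at most $6$}. Suppose $D_v(u,u')\geq7$. Walk around the face from $u$ to $u'$, avoiding $v$, and let $x$ be the first corner with $D_v(u,x)\geq2$. Then $D_v(u,x)\leq5$, so also $D_v(x,u')\geq2$. Let $Y$ consist of $x$ and all inner corners $y\neq v,x$ with $D_y(v,x)\geq3$. By Lemma \ref{Dlemma}, $D_v(y,x)\leq1$ for all $y\in Y$. Hence $u,u'\notin Y$.

Choose $y\in Y$ with $\lambda(v,y)$ minimal. As the chord $vy$ cannot be added, there is an inner corner $z\neq v,y$ with $D_z(v,y)\geq5$. Then $\lambda(v,z)<\lambda(v,y)$, so $z\notin Y$ and $D_z(v,x)\leq2$. Thus $D_z(x,y)\geq3$, and in particular $y\neq x$. Lemma \ref{Dlemma} now gives $D_y(v,z)\leq1$ and $D_y(z,x)\leq1$. This contradicts $y\in Y$.

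\smallskip
\emph{Step 4: Counting.} Go once around $v_i$ and read off the labels at the far ends of the edges. This gives a sequence from some $K$ to $g_{w_i}^{\pm1}K$. By Corollary \ref{cor} ii) for the shorter word $w_i$, the angles at $v_i$ add up to at least $24$. So the sum of all angles is at least $24s$.

For a face $f$, let $p_f$ be the number of its sides on $\partial\ID$ and $q_f$ the number of its other sides. Each of the latter has an inner end, so $q_f\geq2$. There are at most $q_f$ inner corners, with equality only if all corners are inner. We bound the angle sum of $f$.

If $q_f=2$, there is one inner corner. Its neighbours are joined by $p_f$ sides on $\partial\ID$, so its angle is at most $p_f$. If $q_f=3$, either $f$ is a triangle with three inner corners, each of angle at most $4$, or it has at most two inner corners. In both cases the sum is at most $12$. If $q_f\geq4$, the sum is at most $6q_f$. So it is always at most $p_f+12(q_f-2)$.

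Euler's formula gives $\sum_f(q_f-2)=2s-2$. Therefore $24s\leq p+24(s-1)$, contradicting $p\leq23$.
\end{proof}

\begin{theorem}\label{main}
Let $X$ be a smooth complex projective variety of dimension $2n>0$ and let $N\geq483$. Then $x_E\mapsto P_E^N$ identifies
$$\Gamma_N=\big\langle\, x_E\ (E\in\kp)\ \big|\ x_Ex_Fx_E^{-1}=x_{P_E^N(F)}\ (E,F\in\kp)\,\big\rangle$$
with a normal subgroup of $\Aut(\Db(X))$. The stabilizer of $F\in\kp$ in $\Gamma_N$ is generated by the $x_E$ with $E$ equal or orthogonal to $F$.
\end{theorem}

\begin{proof}
The formula $\Phi P_E\Phi^{-1}\cong P_{\Phi(E)}$ shows that the homomorphism is well defined and has normal image. Write $\gamma\in\Gamma_N$ as $x_{E_1}^{c_1}\cdots x_{E_r}^{c_r}$ with $r$ minimal. Hurwitz moves are valid in $\Gamma_N$, and two factors with the same object could be brought together and merged. So the word with letters $(E_i,Nc_i)$ is reduced. The description of the stabilizer follows from Corollary \ref{cor} i).

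If $\gamma$ maps to the identity, it fixes all the $E_i$, which are therefore pairwise orthogonal. If $r>0$, its image then sends $E_1$ to $E_1[-2nNc_1]\not\cong E_1$. Hence $r=0$.
\end{proof}

\begin{remark}
i) The abelianization of $\Gamma_N$ is free on the set of orbits $\kp/\Gamma_N$. For a projective hyperk\"ahler manifold it has infinite rank, as distinct line bundles lie in distinct orbits.

ii) Every $\IP^n$-twist has order exactly $N$ in $\Aut(\Db(X))/\Gamma_N$. Indeed, the stabilizer of $E$ in $\Gamma_N$ shifts $E$ by multiples of $2nN$.
\end{remark}

\begin{example}\label{A2}
Corollary \ref{cor} i) fails if first powers are allowed in words. Let $E,F$ be spherical objects on a K3 surface with $\dim\Ext^*(E,F)=1$. The braid relation of \cite{ST} and the formula $P=T^2$ of \cite{HT} give
$$P_E\,P_{T_F(E)}\,P_F\cong(T_ET_F)^3.$$
The three objects have distinct classes up to sign, so the word is reduced. The right-hand side fixes $E$ up to shift, although $F$ crosses $E$.
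\end{example}

\section{Hyperk\"ahler manifolds}

Let $X$ now be a projective irreducible holomorphic symplectic manifold, so that all line bundles are $\IP^n$-objects. Write $\overline\Aut=\Aut(\Db(X))/\IZ[1]$. Fix a very ample line bundle $\ko(1)$ which embeds $X$ as an intersection of quadrics.

\begin{lemma}\label{finite}
The subgroup of $\overline\Aut$ fixing $\ko,\ko(1),\ldots,\ko(2n)\in\kp$ is finite.
\end{lemma}

\begin{proof}
For $i<j$, the space $\Ext^*(\ko(i),\ko(j))$ is non-zero and sits in degree zero. So an element of the subgroup has a representative $\Phi$ with $\Phi(\ko(i))\cong\ko(i)$ for $0\leq i\leq2n$. It induces automorphisms $\varphi_i$ of $W=H^0(\ko(1))=\Hom(\ko(i),\ko(i+1))$.

Each $\varphi_{i+1}\otimes\varphi_i$ preserves the kernel of $W\otimes W\to H^0(\ko(2))$. The zero set of this kernel in $\IP(W^*)\times\IP(W^*)$ is the diagonal of $X$. Hence the $\varphi_i$ are proportional and induce an automorphism of the polarized manifold $X$. There are only finitely many of these, so it suffices to show that $\Phi\cong{\rm id}$ if all $\varphi_i$ are scalars.

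After rescaling, $\Phi$ fixes the terms and differentials of the Koszul complex of any reduced finite intersection $Z$ of $2n$ hyperplane sections. Convolutions of such complexes are unique \cite{Or}, so $\Phi(\ko_Z)\cong\ko_Z$. Varying $Z$ through a point $x$ gives $\Phi(\ko_x)\cong\ko_x$. Thus $\Phi$ is the tensor product with a line bundle \cite[Cor.\ 5.23]{H}, namely with $\Phi(\ko)\cong\ko$.
\end{proof}

We use the following result of Bestvina, Bromberg and Fujiwara \cite[Sect.\ 3]{BBF}. Let a group $\Gamma$ act on a set $Y$, preserving a family of metrics $d_E$ on $Y\setminus\{E\}$, $E\in Y$. Assume that for some $\theta$:

(a) $\min\{d_E(K,L),d_K(E,L)\}\leq\theta$ for all distinct $E,K,L$;

(b) for given $K,L$, only finitely many $E$ satisfy $d_E(K,L)>\theta$.

\noindent Then $\Gamma$ acts on a graph with vertex set $Y$ which is quasi-isometric to a tree. Moreover, there is a constant $C$ with the following property. If $d_E(g^{-1}E,gE)>C$ and the joint stabilizer of $E$ and $gE$ is finite, then $g$ is loxodromic and acts weakly properly discontinuously.

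A group with such an element is virtually cyclic or \emph{acylindrically hyperbolic} \cite[Thm.\ 1.2]{Os}. In the latter case it is \emph{SQ-universal}, i.e.\ every countable group embeds into one of its quotients \cite{DGO}.

\begin{theorem}\label{hk}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n$, with numerical Grothendieck group $N(X)$. Let $p$ be a prime not dividing $n+1$. Suppose $\Gamma\subset\overline\Aut$ is a subgroup which contains the $\IP^n$-twists along all line bundles and acts by $\pm1$ on $N(X)/p$. Then $\Gamma$ is acylindrically hyperbolic.

In particular, $\Aut(\Db(X))$ and its subgroup generated by all $\IP^n$-twists are SQ-universal.
\end{theorem}

\begin{proof}
Let $Y\subset\kp$ be the $\Gamma$-orbit of $\ko$. Distinct elements of $Y$ cross, since their Euler pairing is $\pm(n+1)$ modulo $p$. Take $\theta=2$. Condition (a) holds by Lemma \ref{dlemma}.

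For (b), suppose $d_E(K,L)>2$. Then $\ell(K,E)$ and $\ell(E,L)$ are less than $\ell(K,L)$. These two numbers determine $E\in Y\setminus\{K,L\}$. Indeed, if $F\neq E$ had the same ones, Lemma \ref{dlemma} would give $d_E(K,F)\leq1$ and $d_E(F,L)\leq1$.

Put $L_j=\ko(j)$ for $0\leq j\leq2n$ and extend this sequence with period $2n+1$. For $k\gg0$ and $j\geq0$ let
$$g_j=P_{L_0}^k\cdots P_{L_{j-1}}^k,\qquad g=g_{2n+1},\qquad F_j=g_jL_j.$$
Then $F_{j+2n+1}=gF_j$, which defines $F_j$ for all $j\in\IZ$. As $\ell(L_{j-1},L_{j+1})=0$, Proposition \ref{rotation} gives
$$d_{F_j}(F_{j-1},F_{j+1})=d_{L_j}(L_{j-1},P^k_{L_j}L_{j+1})>k/7-1.$$
Applying Lemma \ref{dlemma} ii) from both ends, we get
$$d_{F_j}(F_i,F_l)>k/7-3>\max\{C,2\}\qquad\text{for all }i<j<l.$$
In particular, $d_{F_0}(g^{-1}F_0,gF_0)>C$.

By (b), the joint stabilizer of $F_0$ and $gF_0$ has a subgroup of finite index fixing $F_0,\ldots,F_{2n}$. An element fixing $L_0,\ldots,L_{j-1}$ commutes with $g_j$. So by induction this subgroup fixes $L_0,\ldots,L_{2n}$, and it is finite by Lemma \ref{finite}.

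Thus $g$ is loxodromic and weakly properly discontinuous. The group $\Gamma$ is not virtually cyclic, because it also contains $P_\ko$, which fixes a vertex and has infinite order by Proposition \ref{rotation}. This proves the first assertion.

It applies to the group generated by all twists, and to the group of all elements acting by $\pm1$ on $N(X)/p$. The latter has finite index in $\overline\Aut$. A group with an SQ-universal subgroup of finite index is SQ-universal \cite{N}, and so is a group with an SQ-universal quotient.
\end{proof}

\section{Appendix}

Let $E$ be a $\IP^n$-object. Its derived endomorphism algebra is formal \cite{HK1}, i.e.\ quasi-isomorphic to $A=\IC[h]/(h^{n+1})$ with zero differential. So the derived Hom from $E$ defines an exact functor $\bV:\Db(X)\to\Df(A)$ with $H^*\circ\bV=V$. Idempotents split in both categories. Let $\langle E\rangle$ be the thick subcategory generated by $E$.

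\begin{lemma}\label{app}
{\rm i)} The functor $\bV$ identifies $\langle E\rangle$ with the perfect modules. It is bijective on $\Hom(F,G)$ whenever $F$ or $G$ lies in $\langle E\rangle$.

{\rm ii)} The space $\Ext^j_A(S,S)$ is one-dimensional if $j=-2ni$ or $j=-2ni-1$ with $i\geq0$, and zero otherwise. In $\Dsg(A)$ one has $S\cong S[2n]\neq0$.

{\rm iii)} Every $M\in\Df(A)$ has a finite filtration with quotients $H^i(M)\otimes S[-i]$, the highest degree being the subobject. In particular, $\Hom(M,M'[j])$ is finite-dimensional. It vanishes if $j$ exceeds the highest degree of $H^*(M')$ minus the lowest degree of $H^*(M)$.
\end{lemma}

\begin{proof}
i) It is enough to check bijectivity when $F$ or $G$ is a shift of $E$. For $F$ this is clear. For $G$ it follows from (\ref{serre}). Indeed, $A$ is a shift of its linear dual, so morphisms to $A$ in $\Df(A)$ are the same as $A$-linear maps on cohomology.

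ii) Use the periodic resolution
$$\cdots\xrightarrow{\,h\,}A[-2n-2]\xrightarrow{\,h^n\,}A[-2]\xrightarrow{\,h\,}A\to S.$$
It gives the Ext-groups, and shows that $S$ is not perfect. The kernel of $A[-2]\to A$ is $S[-2n-2]$, so $S\cong S[-2n]$ in $\Dsg(A)$.

iii) Let $M_{>i}$ be the sum of $\bigoplus_{j>i}M^j$ and a complement of the cocycles in $M^i$. This is a dg submodule with cohomology $H^{>i}(M)$. If $H^*(M)$ sits in degree $i$, truncating on both sides in this way gives a quasi-isomorphic module in degrees $i-1$ and $i$. On it $h$ acts by zero. This yields the filtration, and the remaining assertions follow from ii).
\end{proof}

\end{document}
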